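\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\newcommand{\mm}{\langle n,n,n\rangle}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[A lower bound for matrix multiplication over every field]{Multiplying $n\times n$ matrices takes at least $(2+\pi/2-o(1))n^2$ multiplications over every field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large $n$ the best published lower bound on the rank of $n\times n$ matrix multiplication is $3n^2-o(n^2)$, proved by Shpilka over $\mathbb{F}_2$ and by Landsberg over $\mathbb{C}$. We prove the lower bound $(2+\pi/2-o(1))n^2$, where $2+\pi/2=3.5707\ldots$. It holds over every field, and it also holds for the number of nonscalar multiplications and divisions in an arbitrary arithmetic circuit. Matrix multiplication factors through a commutative algebra of dimension $3n^2+1$, so no argument that applies to all commutative algebras can give such a bound. Our proof starts from a Koszul flattening that vanishes, which forces the linear forms of a short algorithm to have many syzygies. A density theorem for the exterior algebra then shows that, after a suitable restriction, most syzygies of complementary degrees have as coefficients matrices whose product is zero. These two facts give a differential inequality, and integrating it gives the constant.
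\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Write $\mm$ for the problem of multiplying two $n\times n$ matrices $X$ and $Y$ over a field $F$. A \emph{quadratic algorithm of length $r$} is a polynomial identity
\begin{equation}\label{eq:alg}
XY=\sum_{t=1}^{r}f_t(X,Y)\,g_t(X,Y)\,W_t ,
\end{equation}
where $f_t$ and $g_t$ are linear forms in the $2n^2$ entries of $X$ and $Y$, and $W_t\in F^{n\times n}$. The least such $r$ is the \emph{multiplicative complexity} $L_F(\mm)$. If we require that $f_t$ depend only on $X$ and $g_t$ only on $Y$, the least $r$ is the \emph{rank} $R_F(\mm)$, so $L_F(\mm)\le R_F(\mm)$. The growth of either number determines the exponent of matrix multiplication \cite[Ch.~14 and~15]{BCS97}. Over $\mathbb{C}$ the upper bound on this exponent has fallen from Strassen's $\log_2 7$ \cite{Str69} to $9/4$ \cite{OAI26}.

Lower bounds have moved much less. For $n=3$ and $F=\mathbb{F}_2$, the computations of Wang \cite{Wan26}, Yang et al.\ \cite{Yan26} and Rudich and Rousseau \cite{RR26} led to Tomar's theorem that the rank is $23$ \cite{Tom26}. These proofs enumerate configurations over one finite field and concern one value of $n$. For general $n$, Brockett and Dobkin proved $R_F(\mm)\ge 2n^2-1$ \cite{BD78}. Bshouty obtained $\frac52n^2-o(n^2)$ over $\mathbb{F}_2$ \cite{Bsh89}, and Bl\"aser obtained $\frac52n^2-3n$ over all fields, first for the rank \cite{Bla99} and then for the multiplicative complexity \cite{Bla01}. In 2001 Shpilka reached $3n^2-o(n^2)$ for both measures over $\mathbb{F}_2$ \cite{Shp03}. Landsberg later reached the same value for the rank over $\mathbb{C}$ \cite{Lan14}, and Massarenti and Raviolo improved his error term \cite{MR13}. We know of no published bound with a leading constant above $3$ over any field, and we prove one over all of them.

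\begin{theorem}\label{thm:main}
For every $\eps>0$ there is an $n_0$ such that, for every field $F$ and every $n\ge n_0$,
\[
R_F(\mm)\ \ge\ L_F(\mm)\ \ge\ \Bigl(2+\frac{\pi}{2}-\eps\Bigr)n^2 .
\]
\end{theorem}

Strassen proved that, over an infinite field, quadratic forms that can be computed with $r$ nonscalar multiplications and divisions lie in the span of $r$ products of two linear forms (\cite{Str73}, see also \cite[\S14.1]{BCS97}). A circuit over any field is also a circuit over its algebraic closure, and an algorithm with integer coefficients is an algorithm over $\mathbb{Q}$. Since $2+\pi/2>3.57$, we obtain the following.

\begin{corollary}\label{cor:circuits}
For all sufficiently large $n$, an arithmetic circuit over any field that computes the entries of the product of two generic $n\times n$ matrices contains at least $3.57\,n^2$ nonscalar multiplications and divisions. In particular $R_{\mathbb{Z}}(\mm)\ge 3.57\,n^2$.
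\end{corollary}

We do not decide whether $R_F(\mm)/n^2$ is unbounded. The number $n_0$ given by the proof is very large, and the theorem says nothing about small matrices.

\subsection*{The method}
We look at a part of the problem that is identically zero. If $w^{\tp}X=0$ for a vector $w$, then the outputs $w^{\tp}XYe$ vanish for all vectors $e$. For general $w$ an algorithm has to produce these zeros by cancellation among its products. In Section~\ref{sec:syz} we let $e$ range over a subspace $E$ of bounded dimension, and we record the cancellation in a graded space $Z(E)$ of \emph{syzygies}. A syzygy is a pair of $n\times n$ matrices with entries in the exterior algebra $\Lambda(E)$. For $0\le p\le 1$ a weight $\mu_p$ measures how many syzygies there are in degrees near $p\dim E$. The function
\[
u_E(p)=\frac{2n^2-n-\mu_p(Z(E))}{p}
\]
satisfies $u_E(p)+u_E(1-p)\le 2r$. If the syzygies had negligible weight at $p=1/2$, this would give $r\ge(4-o(1))n^2$. A shorter algorithm must therefore have many syzygies.

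Syzygies can be multiplied as matrices. Section~\ref{sec:prod} shows that if $r=O(n^2)$, then after a small part of $Z(E)$ is discarded, the entries of all these products span a small part of $\Lambda(E)$ in high degrees. A density theorem, proved in Section~\ref{sec:dense}, supplies a decomposable element that is orthogonal to all these entries. From it we obtain matrices over $F$ whose products are zero. After $E$ has been replaced by a subspace a bounded number of times, the coefficients of most syzygies at $p$ and those of most syzygies at $1-p$ lie in two spaces whose dimensions add up to at most $2n^2$.

This forces $u_E$ to decrease at a definite rate. In Section~\ref{sec:limit} we pass to a limit, express the rate as a differential inequality and integrate it. The term $\pi/2$ is the value of $\int_0^1 dp/(p^2+(1-p)^2)$.

\subsection*{Relation to earlier work}
The closest earlier results are those of Shpilka and Landsberg. Both remove about $n^2$ products by substitution, following Bl\"aser, and then show that about $2n^2$ products remain. Shpilka uses a bound on codes for the second step, and Landsberg uses the Koszul flattenings of Landsberg and Ottaviani \cite{LO15}. Lovitz proved that linear flattenings cannot give more than $2N-1$ for complex tensors of format $N\times N\times N$, and he asks for explicit tensors of rank above $3N$ \cite{Lov26}. By Theorem~\ref{thm:main}, matrix multiplication has this property.

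Several of our tools are known. Shpilka also treats quadratic algorithms through the matrices $W_t$. Lemma~\ref{lem:sylvester} is Sylvester's rank inequality applied to a factorization of a Koszul flattening. The spaces $Z(E)$ are Koszul cohomology groups in the sense of Green \cite{Gre84}, who also used the action of the exterior algebra on them \cite{Gre99}. Lemma~\ref{lem:lead} is a form of the standard passage to initial modules (see \cite{AHH97,SW21}). Lemma~\ref{lem:products} uses a familiar property of a matrix of maximal rank in a linear space of matrices \cite{Fla62}, and its general flags play the role of the Borel-fixed subspaces in \cite{LM18}. Proposition~\ref{prop:stable} is an increment argument of the usual kind. Other Ramsey-type theorems for alternating forms are due to Qiao \cite{Qia20} and to Chen and Ye \cite{CY25}. As far as we know, the use of a vanishing flattening, Theorem~\ref{thm:dense} and Proposition~\ref{prop:sep} are new.

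\subsection*{Verification}
The proof of Theorem~\ref{thm:main} is given in full below. It involves no machine computation and depends on none of the results quoted above. Strassen's theorem is used only for Corollary~\ref{cor:circuits}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quadratic algorithms}
The identity \eqref{eq:alg} remains true over any extension of $F$, so we assume from now on that $F$ is infinite. All vector spaces are finite-dimensional. We use the following fact about general choices. If finitely many matrices depend polynomially on a point of an affine space, then there is a point at which all of them attain their maximal ranks.

Let $v=(X,Y)$ and $v'=(X',Y')$ be two pairs of matrices. Evaluating \eqref{eq:alg} at $v+v'$ and subtracting its values at $v$ and at $v'$ gives
\begin{equation}\label{eq:polar}
XY'+X'Y=\sum_{t=1}^{r}\bigl(f_t(v)g_t(v')+g_t(v)f_t(v')\bigr)W_t .
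\end{equation}
This holds in every characteristic, and it is the only form in which we use the algorithm.

\subsection{Modules and weights}\label{subsec:modules}
Let $E$ be a vector space of dimension $k$ and $\Lambda(E)=\bigoplus_q\Lambda^qE$ its exterior algebra. For $\xi\in E^*$ the \emph{contraction} $\iota_\xi$ is the linear operator on $\Lambda(E)$ with $\iota_\xi 1=0$, $\iota_\xi e=\xi(e)$ for $e\in E$, and
\begin{equation}\label{eq:leibniz}
\iota_\xi(\alpha\wedge\beta)=\iota_\xi\alpha\wedge\beta+(-1)^q\,\alpha\wedge\iota_\xi\beta\qquad(\alpha\in\Lambda^qE).
\end{equation}
Contractions anticommute and have square zero, so $\xi\mapsto\iota_\xi$ extends to an action $\varphi\mapsto\iota_\varphi$ of the algebra $\Lambda(E^*)$. This action gives a perfect pairing of $\Lambda^qE^*$ with $\Lambda^qE$. The wedge product $\Lambda^qE\times\Lambda^{k-q}E\to\Lambda^kE$ is a perfect pairing as well. The kernel of $\iota_\xi$ is the subalgebra $\Lambda(\ker\xi)$.

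For a vector space $V$ we grade $\Lambda(E)\otimes V$ by the first factor and let contractions act on that factor. A \emph{module} in $\Lambda(E)\otimes V$ is a graded subspace $Z=\bigoplus_qZ_q$ that is closed under all contractions. The coefficients in $V$ of a homogeneous element can be extracted by contractions. Hence every module satisfies
\begin{equation}\label{eq:support}
Z\subseteq\Lambda(E)\otimes Z_0 .
\end{equation}

For $0\le p\le 1$ the \emph{weight} of a graded subspace $Z\subseteq\Lambda(E)\otimes V$ is
\[
\mu_p(Z)=\sum_{q=0}^{k}p^q(1-p)^{k-q}\dim Z_q ,
\]
with $0^0=1$. Thus $\mu_p(\Lambda(E)\otimes V)=\dim V$. The \emph{restriction} of a module $Z$ to a subspace $E'\subseteq E$ is the module $Z|_{E'}=Z\cap(\Lambda(E')\otimes V)$. Whenever we regard a space as a module in $\Lambda(E')\otimes V$, its weight is computed with $\dim E'$ in place of $k$.

\subsection{Leading coefficients}\label{subsec:lead}
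Let $E'\subseteq E$ and let $e_1,\dots,e_m$ be a basis of a complement of $E'$. For $S\subseteq[m]=\{1,\dots,m\}$ let $e_S$ be the wedge product of the $e_i$ with $i\in S$, in increasing order. We order the subsets of $[m]$ by the integer $\|S\|=\sum_{i\in S}2^i$. Each $s\in\Lambda(E)\otimes V$ has a unique expansion
\[
s=\sum_{S\subseteq[m]}s_S\wedge e_S,\qquad s_S\in\Lambda(E')\otimes V .
\]
For a module $Z$ we put
\[
Z[S]=\{\,s_S : s\in Z,\ s_{S'}=0\text{ for all }S'>S\,\}.
\]
A \emph{$p$-random} subset of $[m]$ contains each element independently with probability $p$.

\begin{lemma}\label{lem:lead}
Let $Z$ be a module in $\Lambda(E)\otimes V$.
\begin{enumerate}[label=(\alph*)]
\item Each $Z[S]$ is a module in $\Lambda(E')\otimes V$, and $Z[S]\subseteq Z[S']\subseteq Z|_{E'}$ whenever $S'\subseteq S$.
\item $\mu_p(Z)=\Ex\,\mu_p(Z[S])$, where $S$ is $p$-random.
\item $\mu_p(Z)\le\mu_p(Z|_{E'})$.
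\item $\mu_p(Z)$ is a nonincreasing function of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $Z[S]$ is graded because $Z$ is. A linear form on $E'$, extended by zero on the $e_i$, acts by contraction on each coefficient $s_S$ separately, so $Z[S]$ is a module. Let $e_i^*$ be the linear form that takes the value $1$ on $e_i$ and vanishes on $E'$ and on the other $e_j$. If $i\in S$ and $s$ is homogeneous with no terms above $S$, then the contraction of $s$ by $e_i^*$ has no terms above $S\setminus\{i\}$, and its coefficient there is $\pm s_S$. Hence $Z[S]\subseteq Z[S\setminus\{i\}]$. Since $Z[\emptyset]=Z|_{E'}$, this proves (a).

Filtering $Z_q$ by the largest $S$ that occurs gives $\dim Z_q=\sum_S\dim Z[S]_{q-|S|}$, which is (b). Part (c) follows from (a) and (b). For (d) take $E'=0$. Then $\mu_p(Z)$ is the expected value of $\dim Z[S]$, and this number does not increase when elements are added to $S$.
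\end{proof}

\section{Decomposable elements of dense modules}\label{sec:dense}

In this section $V=F$, so that modules are subspaces of $\Lambda(E)$ and have weight at most $1$.

\begin{theorem}\label{thm:dense}
For every integer $d\ge1$ and every $\delta\in(0,1)$ there is an integer $k(d,\delta)\ge d$, independent of the field, with the following property. If $\dim E\ge k(d,\delta)$ and $Q\subseteq\Lambda(E)$ is a module with $\mu_\delta(Q)\ge\frac12$, then $Q$ contains $v_1\wedge\dots\wedge v_d$ for some linearly independent $v_1,\dots,v_d\in E$.
\end{theorem}

The proof repeatedly lowers the degree of a form that annihilates $Q$. The next lemma is one step of this process.

\begin{lemma}\label{lem:lower}
Let $Q\subseteq\Lambda(E)$ be a module and let $0\ne\varphi\in\Lambda^jE^*$, with $j\ge1$ and $\iota_\varphi Q=0$. Suppose that $\dim E\ge l+2^l$. Then there are a subspace $E'\subseteq E$ of dimension $l$ and a nonzero homogeneous $\psi\in\Lambda(E'^*)$ of degree less than $j$ such that the module $Q'=\{y\in Q|_{E'}:\iota_\psi y=0\}$ satisfies
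\[
\mu_\delta(Q)\le\delta^j\mu_\delta(Q')+(1-\delta^j)\,\mu_\delta(Q|_{E'}).
\]
\end{lemma}

\begin{proof}
We first find $E'$ of dimension $l$ such that $\varphi$ vanishes on $\Lambda^jE'$, adding one vector at a time. If a subspace of dimension $i<l$ has been found, the next vector has to satisfy $\binom{i}{j-1}\le2^l$ linear conditions. Their solutions form a space of dimension at least $l$, so some solution lies outside the subspace.

Choose $e_1,\dots,e_m$ as in Section~\ref{subsec:lead}, and expand $\varphi=\sum_U\varphi_U\wedge e_U^*$ with $\varphi_U\in\Lambda^{j-|U|}E'^*$. By the choice of $E'$ we have $\varphi_\emptyset=0$. Let $U$ be the smallest set with $\varphi_U\ne0$ and put $\psi=\varphi_U$. Then $1\le|U|\le j$.

We claim that $Q[S]\subseteq Q'$ whenever $S\supseteq U$. Let $y\in Q$ be homogeneous with no terms above $S$. The coefficient of $e_{S\setminus U}$ in $\iota_\varphi y$ is a sum of terms $\pm\iota_{\varphi_{U'}}y_{S'}$ with $U'\subseteq S'$ and $S'\setminus U'=S\setminus U$. For such a pair $\|S'\|-\|S\|=\|U'\|-\|U\|$. A nonzero term has $S'\le S$ and $U'\ge U$, and therefore $S'=S$ and $U'=U$. Since $\iota_\varphi y=0$, we get $\iota_\psi y_S=0$, which proves the claim.

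A $\delta$-random set contains $U$ with probability $\delta^{|U|}\ge\delta^j$. For all $S$ we have $Q[S]\subseteq Q|_{E'}$, and $Q'\subseteq Q|_{E'}$. The inequality now follows from Lemma~\ref{lem:lead}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Call a module \emph{thin} if it contains no nonzero element of the form $v_1\wedge\dots\wedge v_d$. Submodules and restrictions of thin modules are thin. For $0\le j\le d$ and $l\ge d$ let $c_j(l)$ be the supremum of $\mu_\delta(Q)$ over all fields, all $E$ with $\dim E\ge l$, and all thin modules $Q\subseteq\Lambda(E)$ that are annihilated by a nonzero homogeneous form of degree at most $j$. These numbers do not increase with $l$, and we write $c_j$ for their limit. Then $0=c_0\le c_1\le\dots\le c_d\le 1$.

Every thin module $Q$ with $\dim E\ge l$ has $\mu_\delta(Q)\le c_d(l)$. Indeed $Q_d\ne\Lambda^dE$, so some nonzero $\varphi\in\Lambda^dE^*$ vanishes on $Q_d$. The module $\iota_\varphi Q$ is then zero in degree $0$, and it is zero by \eqref{eq:support}. It therefore suffices to prove that $c_d=0$.

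Let $1\le j\le d$. Lemma~\ref{lem:lower} gives
\[
c_j(l+2^l)\le\delta^jc_{j-1}(l)+(1-\delta^j)\,c_d(l).
\]
Here the lemma is applied to modules annihilated by a form of degree exactly $j$. Those annihilated by a form of smaller degree have weight at most $c_{j-1}(l)$, which is at most the right side. Letting $l\to\infty$ gives $c_d-c_j\ge\delta^j(c_d-c_{j-1})$. Combining these inequalities for $j=d,\dots,1$, we obtain
\[
0=c_d-c_d\ge\delta^{d(d+1)/2}(c_d-c_0)=\delta^{d(d+1)/2}c_d .\qedhere
\]
\end{proof}

\section{The syzygies of an algorithm}\label{sec:syz}

In this section and the next we consider a quadratic algorithm \eqref{eq:alg} of length $r$.

\subsection{A general row of the output}
For a vector $w\in F^n$ we define linear forms $a_t$ on $F^n$ by $a_t(e)=w^{\tp}W_te$.

\begin{lemma}\label{lem:general}
Let $1\le k_0\le n$. There are a nonzero $w\in F^n$ and a subspace $E_0\subseteq F^n$ of dimension $k_0$ such that, for every nonzero $e\in E_0$, the matrices $W_t$ with $a_t(e)=0$ span a space of dimension at most $k_0n$.
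\end{lemma}

\begin{proof}
For $T\subseteq[r]$ let $\rho(T,w)$ be the dimension of the span of the rows $w^{\tp}W_t$ with $t\in T$. Choose $w\ne0$ that maximizes $\rho(T,w)$ for every $T$. Comparing $w$ with the $n$ coordinate vectors shows that the $W_t$ with $t\in T$ span a space of dimension at most $n\rho(T,w)$. Next let $E_0$ be spanned by $k_0$ general vectors, so that for every $T$ the restrictions to $E_0$ of the $a_t$ with $t\in T$ span a space of dimension $\min(k_0,\rho(T,w))$. If $0\ne e\in E_0$ and $T=\{t:a_t(e)=0\}$, these restrictions do not span $E_0^*$. Hence $\rho(T,w)<k_0$.
\end{proof}

We fix $k_0$, $w$ and $E_0$ as in the lemma. The value of $k_0$ will be chosen in Section~\ref{subsec:stable}. From now on
\[
V=\{(X,Y)\in F^{n\times n}\times F^{n\times n}: w^{\tp}X=0\},\qquad\dim V=2n^2-n .
\]
Multiplying \eqref{eq:polar} by $w^{\tp}$ on the left gives
\begin{equation}\label{eq:zero}
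\sum_{t=1}^{r}\bigl(f_t(v)g_t(v')+g_t(v)f_t(v')\bigr)\,a_t=0\qquad\text{for all }v,v'\in V .
\end{equation}

\subsection{The profile}
Let $E$ be a nonzero subspace of $E_0$, of dimension $k$. We write $\iota_t$ for the contraction by $a_t|_E$ and put $H_t=E\cap\ker a_t$. The index $t$ is \emph{active} if $H_t\ne E$. By Lemma~\ref{lem:general} the matrices $W_t$ with $t$ not active span a space of dimension at most $k_0n$. We extend $f_t$ and $g_t$ to maps $\Lambda(E)\otimes V\to\Lambda(E)$ and define
\[
D\colon\Lambda(E)\otimes V\to\Lambda(E)\otimes F^{2r},\qquad D(s)=\bigl(\iota_tf_t(s),\ \iota_tg_t(s)\bigr)_{1\le t\le r}.
\]
The map $D$ lowers the degree by one and anticommutes with all contractions.

\begin{definition}\label{def:syz}
For a subspace $V'\subseteq V$ let $Z(E,V')$ be the kernel of $D$ on $\Lambda(E)\otimes V'$, and let
\[
u_{E,V'}(p)=\frac{\dim V'-\mu_p(Z(E,V'))}{p}\qquad(0<p\le1).
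\]
We write $Z(E)=Z(E,V)$ and $u_E=u_{E,V}$. The elements of $Z(E)$ are the \emph{syzygies}, and $u_E$ is the \emph{profile} of $E$.
\end{definition}

Each $Z(E,V')$ is a module, and $Z(E,V')|_{E'}=Z(E',V')$ for $0\ne E'\subseteq E$. An element $s$ is a syzygy exactly when $f_t(s)$ and $g_t(s)$ lie in $\Lambda(H_t)$ for all $t$. The image $I=D(\Lambda(E)\otimes V')$ is a module too. Since $\dim I_q=\binom{k}{q+1}\dim V'-\dim Z(E,V')_{q+1}$ and $Z(E,V')_0=V'$, we have
\begin{equation}\label{eq:image}
u_{E,V'}(p)=\sum_{q=0}^{k-1}p^q(1-p)^{k-1-q}\dim I_q .
\end{equation}
In the next two proofs $e\in E$ is a nonzero vector with $a_t(e)\ne0$ for all active $t$.

\begin{lemma}\label{lem:mono}
The function $u_{E,V'}$ is nonincreasing and takes values in $[0,2r]$. The function $p\mapsto\mu_p(Z(E))$ is Lipschitz on $[0,1]$ with constant $2r$.
\end{lemma}

\begin{proof}
The two components with index $t$ of an element of $I$ lie in $\Lambda(H_t)$, and they vanish if $t$ is not active. For active $t$ the projection $\Lambda(E)\to\Lambda(E/Fe)$ is injective on $\Lambda(H_t)$, because $e\notin H_t$. It also commutes with contraction by the forms that vanish on $e$. Hence it maps $I$ isomorphically onto a module in $\Lambda(E/Fe)\otimes F^{2r}$. By \eqref{eq:image} this module has weight $u_{E,V'}(p)$, and the first claim follows from Lemma~\ref{lem:lead}(d). For $0<p<p'\le1$ we now have
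\[
0\le\mu_p(Z(E))-\mu_{p'}(Z(E))=p'u_E(p')-p\,u_E(p)\le(p'-p)\,u_E(p)\le2r(p'-p),
\]
and the case $p=0$ follows by continuity.
\end{proof}

\begin{lemma}\label{lem:sylvester}
$u_E(p)+u_E(1-p)\le2r$ for $0<p<1$.
\end{lemma}

\begin{proof}
Let $I=D(\Lambda(E)\otimes V)$. Then $I_q$ lies in the space $P_q=\bigoplus_{t\text{ active}}(\Lambda^qH_t)^2$, which has dimension at most $2r\binom{k-1}{q}$. We pair $P_q$ with $P_{k-1-q}$ by
\[
\bigl\langle(\alpha_t,\beta_t)_t,\ (\alpha'_t,\beta'_t)_t\bigr\rangle=\sum_{t\text{ active}}\frac{1}{a_t(e)}\;e\wedge(\alpha_t\wedge\beta'_t+\beta_t\wedge\alpha'_t)\in\Lambda^kE .
\]
This pairing is perfect, since $E=Fe\oplus H_t$ for active $t$. Let $\omega\in\Lambda^{q+1}E$ and $\omega'\in\Lambda^{k-q}E$. The element $e\wedge\omega\wedge\iota_t\omega'$ has degree $k+1$ and is therefore zero. Applying $\iota_t$ to it gives $e\wedge\iota_t\omega\wedge\iota_t\omega'=a_t(e)\,\omega\wedge\iota_t\omega'$. Hence for $v,v'\in V$
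\[
\bigl\langle D(\omega\otimes v),D(\omega'\otimes v')\bigr\rangle=\sum_{t=1}^{r}\bigl(f_t(v)g_t(v')+g_t(v)f_t(v')\bigr)\,\omega\wedge\iota_t\omega' ,
\]
and this vanishes by \eqref{eq:zero}, because $\iota_\xi$ is linear in $\xi$. So $I_q$ and $I_{k-1-q}$ are orthogonal, and
\[
\dim I_q+\dim I_{k-1-q}\le2r\binom{k-1}{q}.
\]
Multiply by $p^q(1-p)^{k-1-q}$, sum over $q$ and use \eqref{eq:image}.
\end{proof}

\section{Products of syzygies}\label{sec:prod}

The two lemmas above use only the vanishing \eqref{eq:zero}. We now use the whole of \eqref{eq:polar}, to show that the syzygies at $p$ and at $1-p$ cannot both be spread over most of $V$.

\begin{proposition}\label{prop:sep}
Let $d,h\ge1$ be integers and let $\delta\in(0,1)$, with $\delta r+k_0n\le h^2/2$. Every subspace $E\subseteq E_0$ with $\dim E\ge k(d,\delta)$ has a subspace $E'$ of dimension $d$ with the following property. For each $p\in[0,1]$ there are subspaces $V_1,V_2\subseteq V$ such that $\dim V_1+\dim V_2\le2n^2$ and
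\[
\mu_p(Z(E',V_1))+\mu_{1-p}(Z(E',V_2))\ \ge\ \mu_p(Z(E))+\mu_{1-p}(Z(E))-4hn .
\]
\end{proposition}

\subsection{The span of the products}
We write an element $s\in\Lambda(E)\otimes V$ as a pair $(X(s),Y(s))$ of $n\times n$ matrices with entries in $\Lambda(E)$. Such matrices are multiplied with the wedge product of their entries.

\begin{lemma}\label{lem:products}
Let $0\ne E\subseteq E_0$, $h\ge1$ and $\delta\in(0,1)$. There is a module $Z'\subseteq Z(E)$ such that
\begin{enumerate}[label=(\alph*)]
\item $\mu_p(Z')\ge\mu_p(Z(E))-2hn$ for all $p\in[0,1]$, and
\item the span $N\subseteq\Lambda(E)$ of the entries of all matrices $X(s)Y(s')$ with $s,s'\in Z'$ is a module, and $\mu_{1-\delta}(N)\le(\delta r+k_0n)/h^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Define a bilinear product on $\Lambda(E)\otimes V$ by
\[
\bigl(\omega\otimes(X,Y)\bigr)*\bigl(\omega'\otimes(X',Y')\bigr)=(\omega\wedge\omega')\otimes(XY'+X'Y).
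\]
For homogeneous $s$ and $s'$ we have $s*s'=X(s)Y(s')\pm X(s')Y(s)$. By \eqref{eq:polar},
\[
s*s'=\sum_{t=1}^{r}\bigl(f_t(s)\wedge g_t(s')+g_t(s)\wedge f_t(s')\bigr)\otimes W_t .
\]
Since $\Lambda(H_t)$ is a subalgebra, the product of two syzygies lies in the graded subspace
\[
\cW=\sum_{t=1}^{r}\Lambda(H_t)\otimes W_t\ \subseteq\ \Lambda(E)\otimes F^{n\times n}.
\]
Put $k=\dim E$. In this ambient space a summand with $t$ active has weight $\sum_q\binom{k-1}{q}(1-\delta)^q\delta^{k-q}=\delta$ at $1-\delta$. The other summands together have weight at most $k_0n$. Hence
\begin{equation}\label{eq:W}
\mu_{1-\delta}(\cW)\le\delta r+k_0n .
\end{equation}

(ii) For vectors $x_1,\dots,x_h,y_1,\dots,y_h\in F^n$ and $0\le i,j\le h$ let
\[
Z^{i,j}=\{\,s\in Z(E): x_1^{\tp}X(s)=\dots=x_i^{\tp}X(s)=0,\ \ Y(s)y_1=\dots=Y(s)y_j=0\,\}.
\]
Choose these vectors in general position, so that $\dim Z^{i,j}_q$ is as small as possible for all $i$, $j$ and $q$. Put $Z'=Z^{h,h}$. Then $Z'=Z(E,V')$ for a subspace $V'$ of codimension at most $2hn$ in $V$, so $Z'$ is a module and (a) holds. The space $N$ is a module by \eqref{eq:leibniz}.

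(iii) Let $s\in Z'_q$, $x\in F^n$ and $1\le i\le h$. We claim that some $s_1\in Z^{i-1,h}_q$ satisfies $x_i^{\tp}X(s_1)=x^{\tp}X(s)$. Consider the linear maps $A=x_i^{\tp}X(\cdot)$ and $B=x^{\tp}X(\cdot)$ on the space $Z^{i-1,h}_q$, which does not depend on $x_i$. The kernel of $A$ is $Z^{i,h}_q$, and replacing $x_i$ by $x_i+\lambda x$ cannot lower its dimension. Hence $\rk(A+\lambda B)\le\rk A$ for all $\lambda\in F$. Let $Az_1,\dots,Az_\rho$ be a basis of the image of $A$, and suppose that $Bs$ is not in this image. Then
\[
(A+\lambda B)z_1,\ \dots,\ (A+\lambda B)z_\rho,\ Bs
\]
are independent for $\lambda=0$, and so also for some $\lambda\ne0$. Since $As=0$, all of them lie in the image of $A+\lambda B$, a contradiction. This proves the claim. In the same way, for $s'\in Z'_q$, $y\in F^n$ and $1\le j\le h$ some $s_2\in Z^{h,j-1}_q$ satisfies $Y(s_2)y_j=Y(s')y$.

(iv) The space $N$ is spanned by the elements $\nu=x^{\tp}X(s)Y(s')y$ with $x,y\in F^n$ and with $s,s'\in Z'$ homogeneous. Fix such an element and a pair $(i,j)\in[h]^2$. Take $s_1$ and $s_2$ as in (iii) and put $W=s_1*s_2\in\cW$. For all $i',j'\in[h]$ we have $Y(s_1)y_{j'}=0$, and therefore
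\[
x_{i'}^{\tp}Wy_{j'}=x_{i'}^{\tp}X(s_1)\,Y(s_2)y_{j'} .
\]
This is zero if $i'<i$ or $j'<j$, and it equals $\nu$ if $(i',j')=(i,j)$.

(v) Order $[h]^2$ lexicographically, and let $\cW^{i,j}$ consist of the $W\in\cW$ with $x_{i'}^{\tp}Wy_{j'}=0$ for all $(i',j')<(i,j)$. By (iv) the image of $\cW^{i,j}$ under $W\mapsto x_i^{\tp}Wy_j$ contains $N$. This map preserves degrees, and its kernel is the next space of the filtration. Hence $\dim\cW_q\ge h^2\dim N_q$ for every $q$. With \eqref{eq:W} this gives (b).
\end{proof}

\subsection{Separating the coefficients}

\begin{proof}[Proof of Proposition~\ref{prop:sep}]
Let $k=\dim E$ and take $Z'$ and $N$ from Lemma~\ref{lem:products}, so that $\mu_{1-\delta}(N)\le\frac12$. Define a graded subspace $Q\subseteq\Lambda(E)$ by
\[
Q_q=\{\,\omega\in\Lambda^qE:\omega\wedge N_{k-q}=0\,\}.
\]
If $\omega\in Q_q$ and $\nu\in N_{k-q+1}$, then $\omega\wedge\nu=0$ for reasons of degree, and \eqref{eq:leibniz} gives $\iota_\xi\omega\wedge\nu=\pm\,\omega\wedge\iota_\xi\nu=0$. Thus $Q$ is a module. Since $\dim Q_q=\binom kq-\dim N_{k-q}$, we have $\mu_\delta(Q)=1-\mu_{1-\delta}(N)\ge\frac12$. By Theorem~\ref{thm:dense}, $Q$ contains a nonzero element $\omega=v_1\wedge\dots\wedge v_d$. Let $E'$ be the span of $v_1,\dots,v_d$.

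We use the notation of Section~\ref{subsec:lead} for $E'\subseteq E$, with $m=k-d$. For $S\subseteq[m]$ let $V_S=Z'[S]_0\subseteq V$ and $\bar S=[m]\setminus S$. By Lemma~\ref{lem:lead}(a) and \eqref{eq:support},
\begin{equation}\label{eq:inside}
Z'[S]\subseteq Z(E',V_S).
\end{equation}

Let $(X,Y)\in V_S$ and $(X',Y')\in V_{\bar S}$. We claim that $XY'=0$. Choose $s\in Z'$ of degree $|S|$ with $s_S=(X,Y)$ and no terms above $S$. Choose $s'\in Z'$ of degree $|\bar S|$ with $s'_{\bar S}=(X',Y')$ and no terms above $\bar S$. The entries of $X(s)Y(s')$ lie in $N_m$, so $\omega\wedge X(s)Y(s')=0$. This expression has the top degree $k$, so a term $S_1$ of $s$ and a term $S_2$ of $s'$ contribute to it only if $S_2=[m]\setminus S_1$. In that case $\|S_1\|+\|S_2\|=\|S\|+\|\bar S\|$. As $S_1\le S$ and $S_2\le\bar S$, this forces $S_1=S$ and $S_2=\bar S$. Therefore
\[
0=\omega\wedge X(s)Y(s')=\pm(\omega\wedge e_{[m]})\otimes XY' ,
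\]
which proves the claim. Exchanging $S$ and $\bar S$ gives $X'Y=0$.

Let $\alpha$ be the dimension of the span of all rows of all $X$ with $(X,Y)\in V_S$, and let $\beta$ be the dimension of the span of all columns of all such $Y$. Define $\alpha'$ and $\beta'$ from $V_{\bar S}$ in the same way. We have shown that $\alpha+\beta'\le n$ and $\alpha'+\beta\le n$. Hence, for every $S$,
\[
\dim V_S+\dim V_{\bar S}\le n(\alpha+\beta)+n(\alpha'+\beta')\le2n^2 .
\]

Finally, if $S$ is $p$-random then $\bar S$ is $(1-p)$-random. By Lemma~\ref{lem:lead}(b) there is an $S$ with
\[
\mu_p(Z'[S])+\mu_{1-p}(Z'[\bar S])\ge\mu_p(Z')+\mu_{1-p}(Z').
\]
By \eqref{eq:inside} and Lemma~\ref{lem:products}(a), the spaces $V_1=V_S$ and $V_2=V_{\bar S}$ have the required properties.
\end{proof}

\subsection{A stable subspace}\label{subsec:stable}
Proposition~\ref{prop:sep} compares the syzygies of $E'$ with those of the larger space $E$. Weights are bounded and can only grow under restriction, so somewhere along a long chain of subspaces they hardly change.

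\begin{proposition}\label{prop:stable}
For all $C,\eps>0$ there is an $n_1$, independent of the field, such that the following holds for every quadratic algorithm with $n\ge n_1$ and $r\le Cn^2$. For a suitable $k_0$ there is a nonzero subspace $E\subseteq E_0$ such that for each $p\in[0,1]$ there are subspaces $V_1,V_2\subseteq V$ with $\dim V_1+\dim V_2\le2n^2$ and
\begin{equation}\label{eq:stable}
\bigl[\mu_p(Z(E))-\mu_p(Z(E,V_1))\bigr]+\bigl[\mu_{1-p}(Z(E))-\mu_{1-p}(Z(E,V_2))\bigr]\le\eps n^2 .
\end{equation}
\end{proposition}

\begin{proof}
Choose integers $M\ge24C/\eps$ and $\ell\ge12(M+1)/\eps$, and choose $\delta\in(0,1)$ with $\delta C\le\eps^2/400$. Put $k_\ell=1$ and $k_i=k(k_{i+1},\delta)$ for $i=\ell-1,\dots,0$. These numbers depend only on $C$ and $\eps$. Let $h=\lfloor\eps n/12\rfloor$. For large $n$ we have $h\ge1$, $k_0\le n$ and $\delta r+k_0n\le h^2/2$. Starting from $E_0$, Proposition~\ref{prop:sep} gives a chain $E_0\supseteq E_1\supseteq\dots\supseteq E_\ell$ with $\dim E_i=k_i$, in which each pair $(E_i,E_{i+1})$ has the property stated there for $(E,E')$.

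Let $\Phi_i(p)=\mu_p(Z(E_i))+\mu_{1-p}(Z(E_i))$. These functions take values in $[0,4n^2]$. They satisfy $\Phi_i\le\Phi_{i+1}$ by Lemma~\ref{lem:lead}(c), and they are Lipschitz with constant $4r$ by Lemma~\ref{lem:mono}. The sums $\sum_{j=0}^{M}\Phi_i(j/M)$ lie in $[0,4(M+1)n^2]$, so for some $i<\ell$ the sum grows by at most $4(M+1)n^2/\ell$ from $i$ to $i+1$. For this $i$ and all $p\in[0,1]$,
\[
\Phi_{i+1}(p)-\Phi_i(p)\le\frac{4(M+1)n^2}{\ell}+\frac{8r}{M}\le\frac23\,\eps n^2 .
\]
Take $E=E_{i+1}$, and take $V_1$ and $V_2$ from Proposition~\ref{prop:sep}. The left side of \eqref{eq:stable} is then at most $\Phi_{i+1}(p)-\Phi_i(p)+4hn\le\eps n^2$.
\end{proof}

\section{The limit profile}\label{sec:limit}

The constant of Theorem~\ref{thm:main} comes from the following inequality.

\begin{lemma}\label{lem:ode}
Let $u\colon(0,1]\to\mathbb{R}$ be bounded, nonincreasing and Lipschitz on $[\eta,1]$ for every $\eta>0$. Suppose that
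\begin{enumerate}[label=(\alph*)]
\item $u(p)+u(1-p)\le2C$ for all $p\in(0,1)$,
\item $u(1)\ge2$, and
\item $-p^2u'(p)-(1-p)^2u'(1-p)\ge2$ for almost all $p\in(0,1)$.
\end{enumerate}
Then $C\ge2+\pi/2$.
\end{lemma}

\begin{proof}
Put $\sigma(p)=p^2+(1-p)^2$ and $G(p)=p^2/\sigma(p)$. Then $G(0)=0$ and $G(1)=1$. The derivative $G'(p)=2p(1-p)/\sigma(p)^2$ is nonnegative and invariant under $p\mapsto1-p$. By (a) and integration by parts,
\[
C\ \ge\ \int_0^1G'(p)\,\frac{u(p)+u(1-p)}{2}\,dp\ =\ \int_0^1G'(p)\,u(p)\,dp\ =\ u(1)+\int_0^1\frac{-p^2u'(p)}{\sigma(p)}\,dp .
\]
Here we integrate over $[\eta,1]$ and let $\eta\to0$. The boundary term at $\eta$ tends to zero because $u$ is bounded, and the last integrand is nonnegative. Since $\sigma(p)=\sigma(1-p)$, (c) gives
\[
\int_0^1\frac{-p^2u'(p)}{\sigma(p)}\,dp=\int_0^1\frac{-p^2u'(p)-(1-p)^2u'(1-p)}{2\sigma(p)}\,dp\ \ge\ \int_0^1\frac{dp}{\sigma(p)} .
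\]
A primitive of $1/\sigma$ is $\arctan(2p-1)$, so the last integral is $\pi/2$. With (b) the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem is false. Then for some $C<2+\pi/2$ there is a sequence of quadratic algorithms with $n\to\infty$ and $r\le Cn^2$, over infinite fields that may vary along the sequence. After passing to a subsequence we can apply Proposition~\ref{prop:stable} to each of them, with values of $\eps$ that tend to $0$. Let $E$ be the subspace that it provides. All limits below are taken along the sequence.

The functions $p\mapsto(\dim V-\mu_p(Z(E)))/n^2$ vanish at $0$ and are Lipschitz on $[0,1]$ with constant $2C$, by Lemma~\ref{lem:mono}. By the Arzel\`a--Ascoli theorem we may assume that they converge uniformly. Then $u(p)=\lim u_E(p)/n^2$ exists for $0<p\le1$, and $p\,u(p)$ is Lipschitz. The function $u$ is bounded and nonincreasing by Lemma~\ref{lem:mono}. We check the three conditions of Lemma~\ref{lem:ode}.

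Condition (a) follows from Lemma~\ref{lem:sylvester}. For (b) take $p=1$ in \eqref{eq:stable}. We have $\mu_0(Z(E))=\dim V$, and the weights of $Z(E,V_1)$ and $Z(E,V_2)$ add up to at most $2n^2$. Hence $\mu_1(Z(E))\le n+\eps n^2$, which gives $u(1)=2$.

For (c) fix $p\in(0,1)$ and $0<\tau<\min(p,1-p)$, and take $V_1$ and $V_2$ as in \eqref{eq:stable}. Put $\Delta(x)=\mu_x(Z(E))-\mu_x(Z(E,V_1))$. Both brackets in \eqref{eq:stable} are nonnegative, so $\Delta(p)\le\eps n^2$. By Definition~\ref{def:syz},
\[
u_E(x)=u_{E,V_1}(x)+\frac{\dim V-\dim V_1-\Delta(x)}{x}.
\]
The function $u_{E,V_1}$ is nonincreasing by Lemma~\ref{lem:mono}, and $\Delta(p+\tau)\ge0$. Therefore
\[
u_E(p)-u_E(p+\tau)\ \ge\ (\dim V-\dim V_1)\Bigl(\frac1p-\frac1{p+\tau}\Bigr)-\frac{\eps n^2}{p},
\]
and, since $p+\tau\le1$,
\[
p(p+\tau)\,\frac{u_E(p)-u_E(p+\tau)}{\tau}\ \ge\ \dim V-\dim V_1-\frac{\eps n^2}{\tau}.
\]
The same inequality holds with $1-p$ and $V_2$ in place of $p$ and $V_1$. The two right sides add up to at least $2n^2-2n-2\eps n^2/\tau$. Dividing by $n^2$ and passing to the limit with $\tau$ fixed, we obtain
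\[
p(p+\tau)\,\frac{u(p)-u(p+\tau)}{\tau}+(1-p)(1-p+\tau)\,\frac{u(1-p)-u(1-p+\tau)}{\tau}\ \ge\ 2 .
\]
For almost every $p$ the function $u$ is differentiable at both $p$ and $1-p$, and letting $\tau\to0$ gives (c). Lemma~\ref{lem:ode} now gives $C\ge2+\pi/2$, a contradiction.
\end{proof}

\section{Remarks}\label{sec:remarks}

A bilinear algorithm of length $r$ factors matrix multiplication through the algebra $F^r$. If other commutative algebras are allowed, then dimension $3n^2+1$ is enough: adjoin a unit to the space of triples of $n\times n$ matrices with the product
\[
(X,Y,W)\cdot(X',Y',W')=(0,\,0,\,XY'+X'Y).
\]
A lower bound that holds equally for all commutative algebras therefore cannot exceed $3n^2+1$. This is an instance of the cactus barrier \cite{Buc26}. Our proof uses the absence of nilpotent elements through Lemma~\ref{lem:general} and \eqref{eq:W}. However far we descend in $E_0$, each index $t$ is either active or belongs to a set whose matrices span only $O(n)$ dimensions.

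The function $u(p)=2+\pi/2-2\arctan(2p-1)$ satisfies the three conditions of Lemma~\ref{lem:ode} with equality for $C=2+\pi/2$. A larger constant would thus need further constraints on the profile. Since $u_E(p)\le 2n^2/p$, Lemma~\ref{lem:sylvester} at $p=1/2$ cannot give more than $4n^2$, and we do not see how to obtain a superquadratic bound in this way.

The proof does not apply to border rank, because an approximate algorithm need not satisfy \eqref{eq:zero}. Over $\mathbb{C}$ the best asymptotic lower bound for the border rank of $\mm$ known to us is $2n^2-\lceil\log_2n\rceil-1$ \cite{LM18}.

\section*{Use of AI tools}
The results, the proofs and the text of this paper were produced by an AI system. The proofs have not been checked in a proof assistant.

\end{document}
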